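\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{constr}[thm]{Construction}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\mcX}{\mathcal{X}}
\newcommand{\mcC}{\mathcal{C}}
\newcommand{\mcN}{\mathcal{N}}
\newcommand{\mcL}{\mathcal{L}}
\newcommand{\Lau}[1]{(\!(#1)\!)}
\newcommand{\Homvf}{\operatorname{Hom}^{\mathrm{vf}}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\lcm}{lcm}

\title[$R$-equivalence over Laurent fields]{$R$-equivalence on rationally connected varieties over Laurent fields}
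\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that any two rational points of a smooth projective rationally connected variety over $k\Lau{t}$ are $R$-equivalent, where $k$ is algebraically closed of characteristic $0$. This answers a question of Colliot-Th\'el\`ene. It applies in particular to every smooth cubic surface, whatever its reduction.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a proper variety over a field $K$. Following Manin \cite{Man}, two points of $X(K)$ are \emph{$R$-equivalent} if they are joined by a chain of $K$-morphisms $\PP^1\to X$ linked at $K$-points. Colliot-Th\'el\`ene asked whether a smooth projective (geometrically) rationally connected variety over $\CC\Lau{t}$ always has a single class \cite[\S 10]{CT11}.

The answer was known to be positive for conic bundles with four degenerate fibers \cite{CTS}, and for rationally simply connected varieties such as complete intersections of low degree \cite{Pir}. Tian \cite{Tia13} treated del Pezzo surfaces of degree $4$ (see also \cite{CT15}) and cubic surfaces with potentially stable reduction. He later proved the analogous statement for zero-cycles on all rationally connected varieties \cite{Tia20}. As far as we know, the question remained open even for cubic surfaces. We settle it in all dimensions.

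\begin{thm}\label{thm:main}
Let $k$ be an algebraically closed field of characteristic $0$, and let $X$ be a smooth projective rationally connected variety over $K=k\Lau{t}$. Then $X(K)$ consists of exactly one $R$-equivalence class.
\end{thm}

Applying this over the finite extensions of $K$ recovers the isomorphism $\mathrm{CH}_0(X)\cong\ZZ$ of \cite{Tia20}. Together with Theorem \ref{thm:kollar} it also gives the following.

\begin{cor}
Let $K$ be a henselian discretely valued field whose residue field is algebraically closed of characteristic $0$. Let $X/K$ be smooth, projective and rationally connected, of positive dimension. Then every finite subset of $X(K)$ lies on a very free rational curve defined over $K$.
\end{cor}

Characteristic $0$ is used throughout, so we do not recover the positive characteristic cases of \cite{Tia13}. Besides standard results, the proof uses one theorem from a recent preprint: Z.~Xu's construction of free rational curves on log Fano orbifolds \cite{Xu}, stated as Theorem \ref{thm:xu}.

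Here is the idea. To an analytic annulus in $X$ we attach a point of the special fiber of a model and a vector of winding numbers. We call this pair a \emph{sector}. Rational curves in the special fiber give relations among sectors. Using the minimal model program and two degeneration arguments, we show that these relations kill the sector of every annulus and connect the sectors of any two rational points (Theorem \ref{thm:sectors}). A gluing lemma then turns relations into rational curves over $K$.

Our use of the minimal model program follows \cite{HX,dFKX,Tia20,Xu}. Moving the source curve in moduli and passing to the limit is the method of \cite{GHS}, used equivariantly in \cite{TZ}. Sectors are an elementary substitute for the contact data of twisted or logarithmic stable maps.

\section{$R$-equivalence and gluing along annuli}

For a smooth variety $U$, let $\Homvf(U)$ be the scheme of very free morphisms $\PP^1\to U$. Evaluation at $0$ and $\infty$ is a smooth morphism $\Homvf(U)\to U\times U$.

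\begin{thm}[Koll\'ar \cite{Kol99}, {\cite[Theorem 23]{Kol04}}]\label{thm:kollar}
Let $L$ be a field of characteristic $0$, henselian for a nontrivial absolute value. Let $X/L$ be smooth, projective and rationally connected, of positive dimension. Any finite set of $R$-equivalent points of $X(L)$ lies in $f(\PP^1(L))$ for some very free $L$-morphism $f$.
\end{thm}

So $x$ and $y$ are $R$-equivalent exactly when $(x,y)$ lifts to an $L$-point of $\Homvf(X)$. By smoothness, \emph{$R$-equivalence classes are open, and $R$-equivalence can be tested over the completion of $L$}. We use both facts freely.

In the next lemma the ground field is $\CC$, or a complete nontrivially valued non-archimedean field of characteristic $0$. A \emph{piece} of a smooth projective curve $C$ is a proper compact domain with smooth boundary in the first case, and a strictly affinoid domain in the second.

\begin{lem}\label{lem:glue}
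Let $V_-,V_+\subset C$ be pieces whose intersection $A$ is a finite disjoint union of closed annuli, possibly over finite extensions. Assume that $V_-\setminus A$ and $V_+\setminus A$ are attached to opposite ends of each annulus. Let $Y\to C$ be smooth and quasi-projective, with analytic sections $f_\pm$ over $V_\pm$. Suppose there is an analytic family $\Phi$ of very free curves in the fibers over $A$ with $\Phi(0)=f_-$ and $\Phi(\infty)=f_+$.

Then there is an analytic section over $V_-\cup V_+$ which is arbitrarily close to $f_\pm$ on $V_\pm\setminus A$ and lies arbitrarily close to the image of $\Phi$ over $A$. It can be chosen to have the same jets as $f_\pm$, to a given order, at finitely many points outside $A$.
\end{lem}

\begin{proof}
Put $E_\pm=f_\pm^*T_{Y/C}$. Identify a neighborhood of $f_\pm$, over $V_\pm$, with a neighborhood of the zero section of $E_\pm$. (Take an affinoid or Stein neighborhood of the section, and split $I\to I/I^2$ for its ideal $I$.) Evaluation is smooth, so a tubular neighborhood of $\Phi$ and the inverse function theorem extend $\Phi$ to an analytic family of rational curves $\Psi(z,a,b)$. Here $z\in A$, the vectors $a\in E_{-,z}$ and $b\in E_{+,z}$ are small, and the curve has value $a$ at $0$ and $b$ at $\infty$.

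Write $V_\pm=V'_\pm\cup A$, where $A_\pm=V'_\pm\cap A$ are disjoint thin collars. Choose a unit $\varphi$ on $A$ with $|\varphi|<1$ on $A_-$ and $|\varphi|>1$ on $A_+$. For small sections $a,b$ of $E_-,E_+$ over $A$, consider the section
\[
z\longmapsto\Psi(z,a(z),b(z))\big(\varphi(z)^m\big).
\]
It equals $a+\epsilon_-(a,b)$ on $A_-$ and $b+\epsilon_+(a,b)$ on $A_+$. As $m\to\infty$, the maps $\epsilon_\pm$ and their Lipschitz constants tend to $0$ in the sup norm. We must find such $a,b$, and small sections $a',b'$ over $V'_-,V'_+$, with
\[
a'-a=\epsilon_-(a,b)\ \text{ on }A_-,\qquad b'-b=\epsilon_+(a,b)\ \text{ on }A_+ .
\]
The left sides define a surjective bounded linear map of Banach spaces, by the solution of the additive Cousin problem on $V_\pm$, or by Tate acyclicity. The open mapping theorem and successive approximation give a solution for large $m$, whose norm tends to $0$. To fix jets, twist $E_\pm$ by a negative divisor.
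\end{proof}

The next lemma adapts an argument of Koll\'ar \cite{Kol00} to open varieties.

\begin{lem}\label{lem:bouquet}
Let $U$ be a smooth, geometrically connected, quasi-projective variety over a field of characteristic $0$, with a very free curve through each geometric point. Then for some component $M$ of $\Homvf(U)$, evaluation factors as $M\to Z\to U\times U$, where $M\to Z$ has geometrically irreducible generic fiber, and $Z\to U\times U$ is finite \'etale with a section over the diagonal.
\end{lem}

\begin{proof}
Let $Z_M$ be the normalization of $U\times U$ in the function field of a component $M$. Choose $M$ so that $Z=Z_M$ has minimal degree.

Suppose we attach very free curves to the members of $M$, and that the possible attachments to the generic member form a geometrically irreducible family. The resulting two-pointed trees are smooth points of the stack of stable maps. They lie in the closure of one component $M'$, and the map to $Z_{M'}$ extends to them by normality. Hence $Z$ dominates $Z_{M'}$, and $Z_{M'}\cong Z$ by minimality. Moving the markings along a tree does not change $M'$.

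For a component $M_1$ and a general point $y$, an \emph{$M_1$-bouquet at $y$} consists of one curve from each geometric component of $\{g\in M_1:g(0)=y\}$, all attached to a contracted $\PP^1$. These form a geometrically irreducible family.

Suppose $Z$ is branched along a prime divisor $\Sigma$. By symmetry, assume that $\Sigma$ dominates the first factor. Choose $M_1$ so that $\{x\}\times g$ meets $\Sigma$ for general $x\in U$ and $g\in M_1$. By freeness it meets $\Sigma$ transversally at general points, so $Z$ does not split over it. Now attach $M_1$-bouquets to $f\in M$ at $f(\infty)$, and move the marking $\infty$ along the member $g$. This lifts $\{x\}\times g$ to $Z$ through the image of $f$. That image can be any point above $(x,g(0))$, a contradiction. By purity, $Z$ is \'etale.

Finally, attach curves at $f(0)$ so as to complete $f$ to an $M$-bouquet, and move both markings to the contracted component. We get a family over the diagonal with geometrically irreducible generic fiber. Its image in $Z$ is a rational section over the diagonal, and this extends to a section.
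\end{proof}

Part (2) below is already known; see \cite{Wu} and the work of Liu cited there. Related constructions that insert rational curves into analytic maps appear in \cite{Gou,DGX}.

\begin{prop}\label{prop:complex}
\begin{enumerate}
\item Let $U/\CC$ be as in Lemma \ref{lem:bouquet}, with smooth projective compactification $\overline U$. Then $\pi_1(U)$ is finite. Let $\alpha,\beta$ be holomorphic arcs in $\overline U$ that map the punctured disc into $U$, and whose small loops define inverse conjugacy classes in $\pi_1(U)$. Then there is a morphism $f:\PP^1\to\overline U$ with $f(\CC^*)\subset U$ whose germs at $0$ and $\infty$ agree with $\alpha$ and $\beta$ to any given order, up to rescaling the parameters.
\item A smooth projective rationally connected variety over the function field of a complex curve $C$ satisfies weak approximation at all places.
\end{enumerate}
\end{prop}

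\begin{proof}
(1) The image of $\pi_1(M)$ in $\pi_1(U)^2$ has finite index. It lies in the graph of an automorphism, because the two evaluations are homotopic. So $\pi_1(U)$ is finite.

Take $f_-(z)=\alpha(\epsilon z)$ on $|z|\le2$ and $f_+(z)=\beta(\epsilon/z)$ on $|z|\ge1/2$. The loop $(f_-,f_+)$ on $|z|=1$ is homotopic into the diagonal, so it lifts to a loop in $Z$. Above a dense Zariski open subset of $U\times U$, the map $M\to Z$ is a fiber bundle with connected fibers. By transversality, a small perturbation of $f_\pm$ fixing the jets moves the loop into that subset. It then lifts to $M$. Approximate the lift by a real analytic lift, extend it to a thin annulus, and apply Lemma \ref{lem:glue} in $\overline U$. If jets of high order are fixed, the punctured discs stay in $U$ by Rouch\'e's theorem.

(2) Take a model with smooth total space, and spread out Lemma \ref{lem:bouquet} over an open subset of $C$. Let $f_-$ consist of local sections with the required jets over small discs. Let $f_+$ be a global section \cite{GHS}, restricted to the complement of smaller discs. The smooth fibers are simply connected, so $f_-$ and $f_+$ are fiberwise homotopic over small circles. Conclude as in (1).
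\end{proof}

\section{Sectors}

Let $W$ be a smooth projective complex variety with a simple normal crossing (snc) divisor $\partial=\sum D_i$ and a morphism $\pi:W\to T$. We also allow $W$ to be an \emph{snc model} over $T=\Spec\CC[[t]]$: a regular flat projective scheme whose special fiber $\sum m_iD_i$ has snc support $\partial$.

\begin{defn}
A \emph{sector} is a pair $(p,a)$, where $p$ is a closed point of $W$ and $a=(a_i)$ is a vector of integers with $a_i=0$ whenever $p\notin D_i$. We put $-(p,a)=(p,-a)$. The sector of an arc not contained in $\partial$ consists of its origin and its contact orders. On an snc model, the \emph{weight} of $(p,a)$ is $\sum m_ia_i$.

A \emph{relation} consists of a morphism $f:\PP^1\to W$ with $\pi f$ constant, and nonzero rational sections $s_i$ of $f^*\OO(D_i)$, such that $s_i$ is the canonical section whenever $f(\PP^1)\not\subset D_i$. The map $f$ may be constant. The sector of the relation at $z\in\PP^1$ is $(f(z),(\ord_zs_i))$.

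A \emph{null set of modulus $N\geq1$} is a set $\mcN$ of sectors, called null, such that:
\begin{itemize}
\item[(N1)] all sectors $(p,Na)$ are null;
\item[(N2)] if a relation has null sectors at all points but one, then the remaining sector is null.
\end{itemize}
Let $\approx$ be the equivalence relation generated by $\alpha\approx\beta$ whenever some relation has sector $\alpha$ at $0$, sector $-\beta$ at $\infty$, and null sectors elsewhere.
\end{defn}

Constant relations show that the null vectors at a point form a group, and that sectors at the same point which are congruent modulo $N$ are equivalent. A sector equivalent to a null sector is null. We use two operations.

\emph{Pull-back.} Let $g:(W',\partial')\to(W,\partial)$ send fibers to fibers, with $g^*D_i=\sum c_{ij}D'_j$. The matrix $(c_{ij})$ pushes forward sectors and relations. So the preimage of $\mcN$ is a null set, and equivalent sectors have equivalent images. Every sector is congruent modulo $N$ to that of an algebraic arc meeting any given dense open set. Hence, if $g$ is birational, every sector lifts up to congruence. This allows us to blow up $W$ and to enlarge $\partial$.

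\emph{Restriction.} Let $E=D_j$ be contracted by $\pi$, with boundary cut out by the other $D_i$. Let $\mcN_E$ consist of the sectors of $E$ that become null for some choice of $a_j$. The orders of a rational section of a line bundle on $\PP^1$ can be prescribed at all points but one. Therefore $\mcN_E$ is a null set, and if $\alpha\approx\beta$ on $E$, then each sector of $W$ above $\alpha$ is equivalent to some sector above $\beta$.

Call $\mcN$ \emph{closed} if each set $\{p:(p,a)\in\mcN\}$ is a countable union of closed subvarieties. Both operations preserve closedness. For closed $\mcN$ and a prime divisor $P$ over $W$, pass to a model on which $P$ is a boundary component, with basis vector $e_P$. The \emph{order} $o(P)$ is the least $o\ge1$ such that $(p,oe_P)$ is null for general $p\in P$, equivalently for all $p\in P$. It divides $N$ and does not depend on the model.

Now let $\mcC$ be a family of nodal curves, not necessarily proper, over a formal or analytic disc with parameter $\lambda$, with smooth generic fiber. Let $f:\mcC\to W$ be a morphism. Let $s_i$ be nonzero meromorphic sections of $f^*\OO(D_i)$, canonical unless $f(\mcC)\subset D_i$. Assume that their horizontal zeros and poles lie on disjoint markings in the smooth locus. A meromorphic map can be put in this form by a base change and blow-ups, which only insert trees of rational curves. On a component $C$ of the special fiber, the sections $(\lambda^{-\ord_Cs_i}s_i)|_C$ define a sector at each point.

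\begin{lem}\label{lem:tree}
The two branches at a node have opposite sectors, and the vector at a marking is the same as on the generic fiber. Let $\Gamma$ be a tree of rational curves in the special fiber, contracted by $\pi f$. Its \emph{ends} are its markings and the points where it meets the rest of the fiber. If all ends but one have null sectors, then so does the last. If all ends but two have null sectors, and these two have sectors $\alpha$ and $-\beta$, then $\alpha\approx\beta$.
\end{lem}

\begin{proof}
Near a node $uv=\lambda^e$ or a marking $u=0$, each $s_i$ is a unit times $\lambda^cu^{a_i}$. This gives the first assertion. At all other points the vector is zero. Each component of $\Gamma$ carries a relation, and the rest follows by induction from the leaves.
\end{proof}

\begin{lem}\label{lem:special}
Let $W$ be a variety and let $\mcN$ be the smallest null set of modulus $N$. Then $\mcN$ is closed. Suppose that the sectors in some fiber of $\pi$ fall into finitely many classes. If $Z$ is an irreducible subvariety of that fiber contained in $\bigcap_{a_i\ne0}D_i$, then the sectors $(p,a)$ with $p\in Z$ are all equivalent.
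\end{lem}

\begin{proof}
Let $k_0$ be a countable algebraically closed field of definition. That a sector is null, or that two sectors are equivalent, is witnessed by finitely many relations. Spread these out over a $k_0$-variety, restrict to a punctured curve germ, and apply Lemma \ref{lem:tree} to each of them in turn. This shows that both properties are preserved when the points specialize over $k_0$. Closedness follows. For the second assertion, enlarge $k_0$ so that $Z$ and representatives of the classes are defined over it, and specialize from a point of $Z$ generic over $k_0$.
\end{proof}

\begin{thm}\label{thm:sectors}
Let $\mcX$ be an snc model of a smooth projective rationally connected variety $X$ over $K=\CC\Lau{t}$. For any null set on $\mcX$:
\begin{enumerate}
\item every sector of weight $0$ is null;
\item the sectors of any two points of $X(K)$ are equivalent.
\end{enumerate}
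\end{thm}

We prove this in Section \ref{sec:proofsectors}.

\section{Sectors and log Fano pairs}

We follow \cite{KM,Kol13} for singularities of pairs. The following is the case $B=0$ of \cite[Theorem 3.1]{Xu}.

\begin{thm}[Xu]\label{thm:xu}
Let $(F,\sum(1-1/r_P)P)$ be a complex projective klt pair of positive dimension, with integers $r_P\ge1$ and ample anti-log-canonical divisor. Over the snc locus of the pair, form the root stack of order $r_P$ along each $P$. There is a nonconstant free morphism from $\PP^1$ to this stack. Its general deformation avoids any given closed subset of codimension at least $2$.
\end{thm}

In this section $T$ is a normal variety, the generic fiber of $\pi:W\to T$ is geometrically integral of dimension $n\geq1$, and $\mcN$ is a closed null set. A plt pair $(F,\Delta)$ over $\CC(T)$ is \emph{adapted} if $F$ is a projective birational model of the generic fiber, $-(K_F+\Delta)$ is ample, and every prime divisor $P\subset F$ has coefficient at least $1-1/o(P)$ in $\Delta$. By the connectedness theorem and the normality of plt boundaries, $\lfloor\Delta\rfloor$ is then zero or geometrically irreducible.

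\begin{prop}\label{prop:fano}
Suppose there is an adapted pair $(F,\Delta)$.
\begin{enumerate}
\item If $\dim T\le1$, the sectors in each fiber fall into finitely many classes.
\item If $D=\lfloor\Delta\rfloor\ne0$, every sector is equivalent to one whose point lies on the center of $D$ in $W$.
\end{enumerate}
\end{prop}

\begin{lem}\label{lem:point}
Proposition \ref{prop:fano} holds when $T$ is a point.
\end{lem}

\begin{proof}
We may assume that $W\to F$ is a morphism. Choose an open set $F^\circ\subset F$, with complement of codimension at least $2$, over which this morphism is an isomorphism and $\partial$ is smooth. Let $\mathcal F\to F^\circ$ be the root stack with orders $o(P)$. On it put $\mcL=\OO(H+\sum P/o(P))$, where $H$ is ample on $F$ and $P$ runs over the components of $\partial\cap F^\circ$. The complement $U$ of the zero section in $\mcL\oplus\mcL$ has trivial stabilizers and is a smooth quasi-projective variety. Free curves in $\mathcal F$ have positive degree on $\mcL$. They therefore lift to free curves in $U$, with general values above two given points.

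We claim that every nonzero effective divisor $\Sigma$ on $F$ meets a free curve of $\mathcal F$. Perturb $\Delta$ to a klt log Fano boundary containing $\Delta_o=\sum(1-1/o(P))P$, and take a small $\QQ$-factorialization. By \cite{BCHM}, a $(-\Sigma)$-minimal model program ends with a fibration of relative Picard number one on which $\Sigma$ is relatively ample. Its general fiber, with the boundary induced by $\Delta_o$, is klt log Fano. Theorem \ref{thm:xu} gives a free curve there, which is also free in the total space. A general such curve lies in $\mathcal F$, because the program extracts no divisors. This proves the claim.

If $U$ had no very free curve, some nonconstant rational function on $U$ would be constant on the general member of every family of free curves (the quotient by free curves; see \cite[IV.4]{Kol96}, \cite{Sta}). By the description of the lifts, it would descend to $F$. This contradicts the claim for a general member $\Sigma$ of the corresponding pencil. So the union of the very free curves in $U$ is nonempty. It is open, is invariant under $\mathrm{GL}_2$, and contains every rational curve that meets it \cite[IV.3.9.4]{Kol96}. By the claim, it is the preimage of an open subset of $F^\circ$ meeting every divisor. After shrinking $F^\circ$, Proposition \ref{prop:complex}(1) applies to $U$. We choose $\overline U$ to map to $W$.

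Over $F^\circ\setminus\partial$ the fibers of $U$ are $\CC^2\setminus0$. So the finite group $G=\pi_1(U)$ is a quotient of $\pi_1(F^\circ\setminus\partial)$. An arc in $W$ meeting $F^\circ\setminus\partial$ lifts to $\overline U$ and defines a conjugacy class in $G$. Let $\alpha,\beta$ be arcs with the same class, and take $e>0$ with $e\equiv-1\pmod{N|G|}$. Apply Proposition \ref{prop:complex}(1) to $\alpha(z)$ and $\beta(z^e)$. Away from $0$ and $\infty$, the resulting curve in $W$ lies in $F^\circ$ and meets each $P$ with orders divisible by $o(P)$. Hence the sectors of $\alpha$ and $\beta$ are equivalent. This proves (1).

For (2), let $\widetilde F\to F$ be the normal $G$-cover. Its ramification index along $P$ divides $o(P)$. So the crepant pull-back of $\Delta$ is effective, and gives a plt log Fano pair \cite[5.20]{KM}. The preimage $\widetilde D$ of $D$ is therefore irreducible. By adjunction and \cite{Zha}, it is rationally connected. Take an equivariant resolution of $(\widetilde F,\widetilde D)$ dominating $W$. By the holomorphic Lefschetz formula, each $g\in G$ fixes a point on the strict transform of $\widetilde D$. Linearize $g$ there and take a general $g$-equivariant arc. It descends to an arc in $W$ of class $g$, with origin on the center of $D$.
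\end{proof}

\begin{lem}\label{lem:adjunction}
Let $T$ be a curve and $0\in T$. Over a neighborhood of $0$, let $W\dashrightarrow W'$ be a birational contraction. Let $(W',\Theta)$ be a $\QQ$-factorial dlt pair in which every prime divisor $P$ has coefficient at least $1-1/o(P)$. Let $E$ be a component of $W_0$ whose transform $E'$ is a component of $\lfloor\Theta\rfloor$. Then every prime divisor $\Sigma\subset E'$ has coefficient at least $1-1/o_E(\Sigma)$ in $\Diff_{E'}(\Theta-E')$, where $o_E$ is the order for $\mcN_E$.
\end{lem}

\begin{proof}
Assume that the coefficient is less than $1$, and take a general surface transversal to $\Sigma$. It is plt, so locally it is a quotient of a bidisc with coordinates $u,v$ by a cyclic group of order $r$ acting freely outside the origin, with $E'$ given by $v=0$. The coefficient equals $1-1/r+\sum\theta_Pl_P/r$. Here $\theta_P$ are the coefficients of the other boundary components through $\Sigma$, and the positive integers $l_P$ are their intersection numbers with $v=0$ in the bidisc \cite[3.45]{Kol13}.

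Since $\sum\theta_Pl_P<1$, at most one such $P$ has $o(P)>1$, and it has $l_P=1$. If it exists, choose $u$ to be its equation and put $o=o(P)$. Otherwise put $o=1$. The coefficient is at least $1-1/(ro)$, so it suffices to show that $o_E(\Sigma)$ divides $ro$.

Substitute $u=u_1^o$. We get a meromorphic map to $W$ from a family of discs with parameter $v$. Each horizontal component of the preimage of $\partial$ maps into a single $P$, with multiplicity divisible by $o(P)$. So all markings have null sectors. Apply Lemma \ref{lem:tree} to the tree over the origin in a resolution of the map. It shows that the sector at the origin of the central disc is null. Its restriction to $E$ is the sector of an arc with contact order $ro$ at a general point of $\Sigma$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:fano}]
We use induction on $n$, and may assume $\dim T>0$. After blowing up, there is a morphism $h:W_\eta\to F$ and an effective $h$-exceptional divisor $Q$ with $-Q$ ample over $F$. We may assume that $\partial$ contains the exceptional divisors and the support of $\Delta$.

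For (2), represent the given sector, modulo $N$, by an algebraic arc $(B,0)\to W$. Choose its generic point above an open subset of $T$ over which all strata are smooth and $(F,\Delta)$ spreads out to a family of plt log Fano pairs. On a resolution of the main component of $W\times_TB$, the base change of $(F,\Delta)$ is adapted to the pulled back null set, and the arc lifts. So we may assume that $T$ is a curve. We work near a fiber $W_0=\sum m_jE_j$, whose support we put in $\partial$.

For small $\delta>0$ the class $-h^*(K_F+\Delta)-\delta Q$ is ample. After blowing up in $W_0$, it is the restriction of a relatively ample $\QQ$-divisor $A$, which we take general with small coefficients. Let $\Theta$ be the sum of $A$, the strict transform of $\Delta$, the $h$-exceptional prime divisors, and the $E_j$. The pair $(W,\Theta)$ is dlt and satisfies the coefficient condition of Lemma \ref{lem:adjunction}. As $(F,\Delta)$ is plt,
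\[
K_W+\Theta\sim_\QQ G+\sum g_jE_j,
\]
where $G$ is effective and its components are exactly the $h$-exceptional divisors. Add a multiple of $W_0$ so that all $g_j\ge0$ and, say, $g_1=0$. Subtract a small multiple of $E_1$ from the class of $A$ and add a multiple of $W_0$ again. Then $g_1=0$ and $g_j>0$ for $j\ne1$.

Run a $(K_W+\Theta)$-minimal model program over $T$ with scaling. It terminates by \cite{BCHM}, since $\Theta$ contains the ample divisor $A$. It does not contract $E_1$. It contracts $G$, by the negativity lemma on the generic fiber. It also contracts every other $E_j$, since a relatively nef divisor supported on a connected fiber is proportional to that fiber. Recall that the program is an isomorphism at the generic point of each log canonical center of each of its models.

Consider the step contracting $E_j$, with extremal ray $R$. As $E_j\cdot R<0$, another component $E_l$ of the fiber has $E_l\cdot R>0$. Slightly lower all coefficients equal to $1$ except those of $E_j$ and $E_l$. Adjunction gives a plt pair on the transform of $E_j$, log Fano over the Stein factorization of the contraction. Its reduced boundary is cut out by $E_l$ and is horizontal. By Lemma \ref{lem:adjunction}, its generic fiber is adapted to $\mcN_{E_j}$. Either this fiber has dimension less than $n$, or the base is a point. By induction or Lemma \ref{lem:point}, every sector of $W$ with point on $E_j$ is equivalent to one with point on $E_l$. Since $E_l$ survives this step, we conclude that every sector over $0$ is equivalent to one with point on $E_1$.

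On the final model, $K+\Theta\sim_\QQ0$. Let $H$ be the transform on $W$ of an ample divisor on that model. Replace $A$ by a general divisor of class $A-\epsilon H$. For small $\epsilon$, each step is still negative for the new pair. So the final pair is dlt and is now log Fano over $T$. By adjunction and Lemma \ref{lem:adjunction}, it induces a pair adapted to $\mcN_{E_1}$. Its reduced boundary is cut out by the closure of $D$, and is nonzero if $D\neq0$. Lemma \ref{lem:point} for $E_1$ gives (2). It also gives (1), because the remaining coordinate of a sector matters only modulo $N$.
\end{proof}

\section{$R$-equivalence and sectors}\label{sec:analytic}

Let $X$ be smooth, projective and rationally connected over $K=\CC\Lau{t}$, of positive dimension. It has a point $x_0\in X(K)$ by \cite{GHS,Gre}. A point of $X(L)$ is \emph{trivial} if it is $R$-equivalent to $x_0$ over $L$. We use Berkovich spaces over complete extensions $L$ of $K$ with countable value group. Let $\KK$ be the completed algebraic closure of $K$.

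For $r\notin|L^*|^{\QQ}$, let $L_r$ be the completion of $L(z)$ for the Gauss norm with $|z|=r$. This is the completed residue field of a point of type $3$ of $\PP^1_L$. A \emph{loop} is a germ of an analytic map to $X$ at a point of type $3$. It is defined on an annulus, and it gives a point of $X$ over the completed residue field. The local ring at a point of type $2$ or $3$ is a henselian valued field \cite[2.3.3]{Ber}.

At a closed point $p$ of an snc model $\mcX$, write $\widehat\OO_p=\CC[[x,y]]$ with $t=\prod x_i^{m_i}$, where the $x_i$ define the components through $p$. The points of $X$ specializing to $p$ form the open analytic subset
\begin{equation}\label{eq:tube}
\Big\{(x,y):\ |x_i|<1,\ |y_j|<1,\ \prod x_i^{m_i}=t\Big\}.
\end{equation}

\begin{lem}\label{lem:N}
There are an snc model $\mcX$ and an integer $N\geq2$ such that a point $\xi\in X(L)$ specializing to a closed point is trivial whenever all the $x_i(\xi)$ are $N$-th powers in $L$.
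\end{lem}

\begin{proof}
The scheme $M$ of very free curves with $f(0)=x_0$ maps smoothly onto $X$ by evaluation at $\infty$. Analytic \'etale morphisms are locally finite. So $X$ is covered by finitely many strictly affinoid domains, each having a finite \'etale cover that lifts to $M$. By Raynaud's theorem \cite{BL} and resolution, these domains come from Zariski open subsets of the special fiber of an snc model. For each $p$, one of the covers pulls back to a finite \'etale cover of $\Spec\widehat\OO_p[1/t]$ of bounded degree. By Abhyankar's lemma it is split by the $N$-th roots of the $x_i$, for a uniform $N$.
\end{proof}

We fix $\mcX$ and $N$ for the rest of the section. Suppose $L$ has residue field $\CC$. An \emph{index} on $L$ is a surjective homomorphism $\nu:L^*\to\ZZ$ which factors through the value group and has divisible kernel. It extends to $\overline L^*\to\QQ$. Then $L$ has a unique extension of each degree $d$, and $\nu$ maps its multiplicative group onto $\frac1d\ZZ$. For example, $\ord_t$ is an index on $K$.

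\begin{lem}\label{lem:cap}
Let $\Omega$ be $\PP^1_L$ or a closed disc centered at $0$. Take a finite Galois-stable set of disjoint closed geometric discs in $\Omega$, with boundary points of type $3$. Let $h$ be an $L$-analytic map to $X$, defined near the closure of their complement.
\begin{enumerate}
\item If the boundary loops of $h$ are trivial, there is an analytic map $g:\Omega\to X$ which, away from arbitrarily thin annuli around the boundary points, is arbitrarily close to $h$ outside the discs and to $x_0$ inside them.
\item Suppose $L$ has an index $\nu$. Suppose one of the discs avoids $0$ and $\infty$, its center $c$ has $\nu(c)\ne0$, and its loop is trivial over the completed algebraic closure of $L$. Then for all sufficiently divisible $m$, the loops of $h(z^m)$ at the preimages of this disc are trivial without extending $L$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Theorem \ref{thm:kollar}, over the local ring at each boundary point, gives a family of very free curves joining $h$ to $x_0$ over an annulus. Apply Lemma \ref{lem:glue}.

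(2) The disc is defined, and its loop is trivial, over some finite extension $L'$ of $L$. Each geometric component of the preimage maps isomorphically to the disc. Its field of definition $L''$ contains a point of that component, obtained by averaging the conjugates of a center over $L''$. This point has index $\nu(c)/m$. Hence $L''\supset L'$ for sufficiently divisible $m$, and the completed residue field at the boundary contains $L''$.
\end{proof}

For $r\notin|\KK^*|$ we consider two fields with an index:
\begin{itemize}
\item $L^0_r=\KK_r$, where $\nu$ is the exponent of $|z|$ in the absolute value;
\item $L^1_r$, the completion of $\bigcup_mK_r(z^{1/m})$, where $\nu$ is the exponent of $|t|$.
\end{itemize}
A point $\xi\in X(L^w_r)$ specializing to $p$ has a sector $(p,(\nu(x_i(\xi))))$ of weight $w$. Every sector of weight $w$ occurs, by \eqref{eq:tube}, because $\ker\nu$ is divisible and has dense absolute values.

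\begin{lem}\label{lem:local}
Let $L=L^w_r$.
\begin{enumerate}
\item If $h$ is an analytic map to $X$ from an open disc over $L$ centered at $0$, then $h(c)$ is $R$-equivalent to $h(0)$ for every $L$-point $c$ of the disc.
\item Suppose $\xi,\xi'\in X(L)$ have sectors congruent modulo $N$. If $\xi$ is trivial, so is $\xi'$.
\end{enumerate}
\end{lem}

\begin{proof}
First consider a map from an open disc or annulus over $L$ whose concentric loops are geometrically trivial. We claim that any two $L$-points of the source have $R$-equivalent images. Cut along one or two concentric circles so as to keep both points. Move the points to $0$ and $\infty$, and rescale so that the centers of the discarded discs have nonzero index. Lemma \ref{lem:cap} gives a morphism $\PP^1_L\to X$ whose values at $0$ and $\infty$ are arbitrarily close to the two images. The claim follows.

For (1), apply the claim to $u\mapsto h(cu^N)$ and the points $0,1$. Its loops are geometrically trivial by Lemma \ref{lem:N}.

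For (2), let $d$ be the greatest common divisor of the $m_i$ at $p$. If $w=1$, then $d=1$. If $w=0$, apply an automorphism of $\KK/K$ to $\xi$, which preserves its sector and its triviality. In both cases we may thus assume that $\prod x_i^{m_i/d}$ takes the same value at $\xi$ and $\xi'$. By (1) we may also assume that their $y$-coordinates agree. Let $\Lambda$ be the lattice of vectors of weight $0$ at $p$. Then $x(\xi')/x(\xi)\in\Lambda\otimes L^*$ has index in $N\Lambda$, so it is an $N$-th power.

Write its $N$-th root in a basis of $\Lambda$, and split each coordinate into many factors of nearly equal absolute value. Applying these factors in turn, we pass from $\xi$ to $\xi'$ by moves $x_i\mapsto c^{Ne_i}x_i$, with $e\in\Lambda$ and $c\in L^*$. The vectors $(\log|x_i|)$ stay close to the segment between their initial and final values, so we remain in \eqref{eq:tube}. For each move, apply the claim to the map $u\mapsto((u^{Ne_i}x_i),y)$. It is defined on an open annulus containing $1$ and $c$, and its loops are geometrically trivial by Lemma \ref{lem:N}.
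\end{proof}

Call a sector of weight $w\in\{0,1\}$ \emph{good} if, for every $r$, the points of $X(L^w_r)$ with this sector are trivial. By Lemma \ref{lem:local}, it suffices to find one trivial point with a congruent sector for each $r$.

\begin{constr}\label{con:lift}
Let $(f,s_i)$ be a relation on $\mcX$, with coordinate $\zeta$ on $\PP^1$. Suppose its weights are $w$ at $0$, $-w$ at $\infty$, and $0$ elsewhere. Put $J=\{j:f(\PP^1)\subset D_j\}$ and $m_J=\sum_Jm_j$. Near the generic point of the image of $f$, write $t=u\prod_Jx_j^{m_j}$ with $u$ a unit, and use the $x_j$ to trivialize the $\OO(D_j)$. The order of the function $u(f)\prod_Js_j^{m_j}$ at each point is the weight there. After scaling one $s_j$, this function is $\zeta^w$.

If $w=0$, work on $\PP^1_\KK$ and put $c=t^{1/m_J}$ and $\zeta=z$. If $w=1$, work on $\PP^1_K$ and put $c=1/z$ and $\zeta=tz^{m_J}$. In both cases $t=\zeta^wc^{m_J}$. Let $\eta$ be the Gauss point with $|\zeta|=1$, whose residue field is $\CC(\zeta)$. Consider the locally defined morphism
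\[
\mcX\times\mathbb G_m^J\longrightarrow\Spec\CC[[t]][X_j,e^{\pm1}]\big/\big(e\textstyle\prod X_j^{m_j}-t\big)
\]
given by $X_j=x_j/v_j$ and $e=u\prod v_j^{m_j}$. It is smooth along $\bigcap_JD_j\times\mathbb G_m^J$, since it pulls back the boundary components to the $D_j$ and is smooth on this stratum. By Hensel's lemma, the point $X_j=c$, $e=\zeta^w$ has a lift over the local ring at $\eta$ whose reduction is $(f,(s_j))$.

This gives an analytic map $h$ to $X$, defined outside finitely many closed discs in distinct residue directions at $\eta$. For loops close to $\eta$, the specialization and the indices are read off from $f$ and the orders of the $s_i$. If $w=0$, the loops around a finite point $z_0$ have the sector of the relation at $z_0$. If $w=1$, the loops with $|\zeta|$ slightly less than $1$ have the sector of the relation at $0$. In both cases, the loops with $|\zeta|$ slightly greater than $1$ have the negative of the sector at $\infty$.
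\end{constr}

\begin{lem}\label{lem:good}
\begin{enumerate}
\item If all sectors of a relation have weight $0$, and all but one are good, then all are good.
\item Suppose every sector of weight $0$ is good. Consider a relation with sectors $\alpha$ at $0$ and $-\beta$ at $\infty$, where $\alpha,\beta$ have weight $1$, and with weight $0$ elsewhere. Then $\alpha$ is good if and only if $\beta$ is good.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Put the exceptional sector $\gamma$ at $\infty$ and take $h$ from Construction \ref{con:lift}. Fill in the other discs by Lemma \ref{lem:cap}(1). We get a map $g$ on a disc of radius greater than $1$, with a concentric loop of sector $-\gamma$. Rescaling $z$ beforehand, we can give this loop any prescribed radius $r$. By Lemma \ref{lem:local}(1), $g(z)\in X(L^0_r)$ is $R$-equivalent to $g(0)\in X(\KK)$, which is trivial. So $-\gamma$ is good, and the substitution $z\mapsto1/z$ shows that $\gamma$ is good.

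(2) Suppose $\alpha$ is good, take $h$ as above, and fix $r$. Substitute $t^{Nj}z^l$ for $z$, with $j\in\ZZ$ and $l>0$. This preserves the sectors at the two ends modulo $N$. Since $r\notin|\KK^*|$, we can choose $j,l$ so that $|z|=r$ lies in the outer end, where the sector is congruent to $\beta$.

Fix a loop in the inner end. As $\alpha$ is good, it becomes trivial after $z\mapsto z^m$ for sufficiently divisible $m$. The discs that avoid $0$ and $\infty$ have geometrically trivial loops by hypothesis. Their centers have $\ord_t$ equal to $-(1/m_J+Nj)/l\ne0$. By Lemma \ref{lem:cap}, after $z\mapsto z^m$ we can fill in these discs and the inner one. We get a map $g$ on a disc of radius greater than $r^{1/m}$, with $g(0)$ trivial. The point $g(z^{1/m})\in X(L^1_r)$ has sector congruent to $\beta$, and is trivial by Lemma \ref{lem:local}(1). So $\beta$ is good. For the converse, exchange the ends by $z\mapsto1/z$.
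\end{proof}

Put $N'=N\lcm(m_i)$. Let $\mcN_X$ be the set of sectors whose weight is divisible by $N'$ and which are congruent modulo $N$ to a good sector of weight $0$.

\begin{cor}\label{cor:loops}
The set $\mcN_X$ is a null set of modulus $N'$. If Theorem \ref{thm:sectors}(1) holds for $\mcX$, then every sector of weight $0$ is good, and every loop over $\KK$ can be approximated by the germs of morphisms $\PP^1_\KK\to X$.
\end{cor}

\begin{proof}
The sectors $(p,0)$ are good by Lemma \ref{lem:N}, which gives (N1). The weights in a relation sum to $0$. If they are divisible by $N'$, we can make them all $0$ by multiplying one $s_j$, $j\in J$, by the $N$-th power of a rational function. Thus Lemma \ref{lem:good}(1) gives (N2). Theorem \ref{thm:sectors}(1) now implies that all sectors of weight $0$ are good, so all loops over $\KK$ are trivial. Given a loop, apply Lemma \ref{lem:cap}(1) to the two discs complementary to a small annulus around it.
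\end{proof}

\section{Proof of Theorem \ref{thm:sectors}}\label{sec:proofsectors}

We use induction on $n=\dim X$, the case $n=0$ being clear. We may take $\mcN$ to be the smallest null set of some modulus $N\ge2$.

The statement depends only on $\mcX$ modulo $t^2$. Indeed, the sectors of $K$-points are the $(p,e_i)$ with $p\in D_i$ a smooth point of the special fiber. Apply Greenberg's theorem \cite{Gre} to the arc defined by $\mcX$ in a Hilbert scheme, within its Zariski closure. This allows us to assume that $\mcX$ comes from a smooth projective variety $W$ fibered over a curve, $\pi:W\to B$, at a point $0\in B$, and that the generic fiber is rationally connected. We take $\partial$ to be the support of $W_0$, and $t$ to be a rational function on $B$ that is a parameter at $0$. By \cite{BCHM}, the generic fiber is birational to a terminal Fano variety, or to a Mori fiber space over a base of positive dimension.

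\subsection*{Part (1) in the Fano case}
Every horizontal divisor has order $1$. By Proposition \ref{prop:fano}(1) and Lemma \ref{lem:special}:
\begin{itemize}
\item[$(*)$] for $a\ne0$, whether $(p,a)$ is null depends only on $a$ and on the connected component of $p$ in $\bigcap_{a_i\ne0}D_i$.
\end{itemize}

Let $(p,a)$ have weight $0$. Choose \'etale coordinates at $p$ with $t=\prod x_i^{m_i}$. For large $c$, the formulas $x_i=\lambda^cu^{a_i}$, $y=0$ define an algebraic map from the germ $\{uv=\lambda\}$ to $W$, under which $t$ is a power of $\lambda$. Compactify, apply semistable reduction away from the node, and add markings. We obtain a stable pointed curve over a trait, with smooth generic fiber, mapping into the fibers of $\pi$. Its special fiber $C_0$ has a node $q_0$ with sector $(p,a)$.

Attach very free curves of $X$ to the generic fiber, at points specializing to general points of $C_0$. For a suitable choice, the comb deforms to a map $f$ from a smooth curve to a smooth fiber with $H^1(f^*T_\pi)=0$ \cite[II.7]{Kol96}, \cite[\S2]{GHS}. So the comb lies in a component of the stack of stable maps to the fibers of $\pi$ that dominates $\overline{\mathcal M}_{g,m}\times B$.

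Choose a finite cover $\widetilde M\to\overline{\mathcal M}_{g,m}$ by a normal projective variety. Pull back the component, and cover a component of the result that maps onto it by a smooth projective variety $S$. We have a surjection $\rho:S\to\widetilde M\times B$ and a generically smooth family of nodal curves $\mcC\to S$ mapping to $W$. Let $s_0$ be the limit of a lift of the comb, with $\rho(s_0)=(c_0,0)$. Let $Z$ be the connected component of $s_0$ in $\rho^{-1}(c_0,0)$.

For $s$ above $c_0$, the preimage of $q_0$ in $\mcC_s$ is a node or a tree of rational curves. Call a node \emph{main} if it lies on the path between the two branches of $q_0$. Each node has a sector, up to sign. Its vector consists of the winding numbers of local equations of the $D_i$ along the vanishing cycle, in nearby fibers with $t\ne0$. This is well defined because the complement of a divisor in a ball is connected. Along a general arc through $s$, it is the sector of Lemma \ref{lem:tree}. There is no horizontal boundary, so that lemma shows that the main nodes of $\mcC_s$ are either all null or all non-null.

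If $s'$ is close to $s$ and also lies above $c_0$, then each main node of $\mcC_{s'}$ is close to a main node of $\mcC_s$ and has the same vector. By $(*)$, whether the main nodes are null is locally constant on $Z$, hence constant.

The finite part of the Stein factorization of $\rho$ is an open map, since its target is normal. So some $s\in Z$ is a limit of points $s'$ above $c_0$ with $t(s')\ne0$. The curves $\mcC_{s'}$ miss $\partial$, so their vectors are zero. Hence $\mcC_s$ has a null main node. Therefore the main node of $\mcC_{s_0}$, whose sector is $(p,a)$, is null.

\subsection*{Part (1) in the fibered case}
There are a birational morphism $X'\to X$ and a surjection $X'\to Y$ of smooth projective rationally connected $K$-varieties, with $0<\dim Y<n$ and rationally connected general fibers. We compute sectors on $\mcX$, through $X'\to X$.

Let $\alpha$ have weight $0$. By \eqref{eq:tube} it is the sector of a loop at some $|z|=r$, defined over a finite extension of $K$. After a small perturbation, the loop lifts to a loop $\ell$ in $X'$ lying above the open subset of $Y$ where the fibers are smooth and rationally connected. By induction and Corollary \ref{cor:loops}, its image in $Y$ can be approximated by a morphism $f:\PP^1\to Y$. By density we may take $f$ to be defined over $\overline K$. By the implicit function theorem we may perturb $\ell$, keeping its sector, so that it lies above $f$.

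By \cite{GHS}, $f$ has a lift $\sigma:\PP^1\to X'$. The sector $\beta$ of $\sigma$ at $|z|=r$ is the sector of a node in a suitable semistable model of $\PP^1$. It is null by Lemma \ref{lem:tree}.

All these data are defined over some $\CC\Lau{t^{1/e}}$. On a thin annulus around $|z|=r$, each of $\ell$ and $\sigma$ specializes to a single point, and its coordinates $x_i$ have the form $c_iz^{a_i}(1+\epsilon_i)$ with $|\epsilon_i|<1$. Put $t^{1/e}=\tau^b$ and $z_0=\tau^{b'}$, where $b\equiv0$ and $b'\equiv1\pmod N$. The ratios $b'/b$ are dense, so we may take $z_0$ in this annulus, with $X'_{f(z_0)}$ smooth and rationally connected.

The $\CC\Lau{\tau}$-points $\ell(z_0)$ and $\sigma(z_0)$ of this fiber define arcs in $\mcX$, whose sectors are congruent to $\alpha$ and $\beta$ modulo $N$. Pull $\mcN$ back to an snc model of the fiber that maps to $\mcX$. The fiber has dimension less than $n$, so part (2) applies to it and gives $\alpha\approx\beta$. Hence $\alpha$ is null.

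\subsection*{Part (2)}
Put $d=N\lcm(m_i)$. A sector whose weight is divisible by $d$ is congruent modulo $N$ to one of weight $0$, so it is null by (1).

Let $x,y\in X(K)$ have sectors $(p,e_i)$ and $(q,e_j)$. Over $\overline{\CC\Lau{\lambda}}$, let $C$ be the normalization of the curve
\[
t\,(z-1)^d=\lambda z\quad\text{in }B\times\PP^1 .
\]
It has two points above $0\in B$, namely $z=0$ and $z=\infty$, where $t$ vanishes to orders $1$ and $d-1$. The ground field is abstractly isomorphic to $\CC$. So Proposition \ref{prop:complex}(2) gives a $B$-morphism $C\to W$ approximating $x$ at the first point and $y$ at the second. Its sectors there are $(p,e_i)$ and $(q,(d-1)e_j)$.

Put $\lambda=\mu^d$ and normalize the total space. Near $z=1$ and $0\in B$, it is given by $\tau(z-1)=\mu$ with $t=z\tau^d$. So the part of the special fiber above $0\in B$ is the $z$-line. It meets the rest of the fiber in one node, and $t$ vanishes to order $d$ on the other branch.

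After resolving the map to $W$, the $z$-line becomes a tree of rational curves with three ends. Two are the markings $z=0,\infty$. The third has weight $-d$ and is therefore null. Lemma \ref{lem:tree} gives $(p,e_i)\approx(q,(1-d)e_j)\approx(q,e_j)$. \qed

\section{Proof of Theorem \ref{thm:main}}

The set $X(K)$ is nonempty by \cite{GHS,Gre}. Assume $\dim X>0$ and let $x_0,y\in X(K)$. These data are defined over $k_0\Lau{t}$ for a countable algebraically closed field $k_0$, which we embed in $\CC$. By Greenberg's theorem and the Nullstellensatz, a variety over $k_0\Lau{t}$ with a $\CC\Lau{t}$-point has a rational point. Applying this to the fiber of $\Homvf(X)$ above $(x_0,y)$, we reduce to $k=\CC$.

We use the notation of Section \ref{sec:analytic}. By Theorem \ref{thm:sectors}(1) and Corollary \ref{cor:loops}, all sectors of weight $0$ are good. By Theorem \ref{thm:sectors}(2) for the null set $\mcN_X$, the sectors of $x_0$ and $y$ are linked by a chain of relations. In each of them the weights are congruent modulo $N'$ to $1$ at $0$, to $-1$ at $\infty$, and to $0$ elsewhere. Multiplying one $s_j$ by an $N$-th power makes these congruences equalities, without changing the sectors modulo $N$.

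The sector of $x_0$ is good, since $x_0\in X(L^1_r)$ is trivial. By Lemma \ref{lem:good}(2), the sector of $y$ is good. So $y$ is trivial over $L^1_r$, and hence over $K_r(z^{1/m})\cong K_{r^{1/m}}$ for some $m$. Apply Lemma \ref{lem:cap}(1) to the constant map $y$ on the complement of the disc $|z|\le r^{1/m}$. We obtain a $K$-morphism $g:\PP^1\to X$ with $g(0)$ arbitrarily close to $x_0$ and $g(\infty)$ arbitrarily close to $y$. Since $R$-equivalence classes are open, $x_0$ and $y$ are $R$-equivalent over $K$. \qed

\end{document}
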